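# Local embeddability of pseudoconcave $CR$ manifolds of arbitrary codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth abstract $CR$ manifold, of any codimension, is locally embeddable at every point where it is $2$-pseudoconcave. More generally, some Levi forms may vanish: it suffices that the point be regular and of finite kind, and that every nonzero Levi form have two positive eigenvalues. Two cannot be replaced by one. On these manifolds $CR$ vector bundles are locally trivial and the Poincaré lemma holds in degree one. The hypothesis is satisfied by minimal orbits of arbitrarily high kind in complex flag manifolds, and by all $CR$ structures modelled on them.

**Contents**

§1. Introduction
§2. Preliminaries on $CR$ manifolds
§3. Deformations of an almost complex structure
§4. Weighted estimates
§5. An integrability theorem
§6. The formal complexification and its nilpotent model
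§7. A gauge for the model
§8. The embedding theorem
§9. $CR$ bundles and minimal orbits

## §1. Introduction

A basic question about an abstract $CR$ manifold is whether it can be realized, near a given point, as a submanifold of a complex space. The answer is positive for complex structures ([NeN]) and for real analytic $CR$ structures ([AnH]). For smooth structures it depends on the Levi form. In codimension one there are counterexamples in dimension three ([Ni]) and in Lorentzian signature ([JT]). Embedding theorems were proved for strictly pseudoconvex structures of dimension at least seven ([Ku], [Ak], [W2]), and for Levi forms having three eigenvalues of each sign ([C]).

In higher codimension the natural condition is pseudoconcavity (see [HN1]). It was weakened in [HN2] to *essential pseudoconcavity*, which allows some Levi forms to vanish. Altomani, Medori and Nacinovich showed in [AMN] that most minimal orbits in complex flag manifolds have this weaker property, and they presented these orbits as a guide for analysis on abstract $CR$ manifolds. Much of that analysis, including holomorphic extension and the Poincaré lemma, requires a local embedding.

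The closest results in higher codimension that we know concern deformations of a manifold that is already embedded. These are small deformations of compact pseudoconcave manifolds ([P], [L]) and compactly supported deformations of $2$-pseudoconcave quadrics ([BH]). To our knowledge, no amount of pseudoconcavity was known to imply local embeddability in codimension larger than one.

Our main result, Theorem 8.1, is the following.

> *Let $M$ be a smooth $CR$ manifold of arbitrary codimension, and $p$ a regular point of finite kind. If every nonzero Levi form at $p$ has at least two positive eigenvalues, then $M$ is locally embeddable at $p$. In particular, every $2$-pseudoconcave $CR$ manifold is locally embeddable.*

Nothing is assumed about the ranks or the kernels of the individual Levi forms.

The general plan comes from Catlin [C]. We extend the $CR$ structure to an almost complex structure that is integrable to infinite order along $M$, and we correct it on a thin domain pinched along the boundary of a ball of $M$. Two further ingredients are needed.

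The first is a weight $\Psi$ that tends to $+\infty$ on $M$ and whose complex Hessian has three positive eigenvalues, including at the conormal directions where the Levi form vanishes. We obtain it from the Levi-Tanaka algebra.

The second is an iteration that needs no estimate for the $\bar\partial$-Neumann problem, since no such estimate is available when there are only two eigenvalues. Each step solves a Dirichlet problem with the weight $e^{t\Psi}$. The remaining error is almost harmonic, and therefore it is controlled with the stronger weight $e^{(t+\kappa\sqrt t)\Psi}$. The step costs a layer of the domain of thickness $O(t^{-1}\log t)$. As $t$ grows quadratically with the number of steps, the total thickness is finite.

The tools used in these steps are classical. They are the weighted estimates of [AnV] and [Hö], applied as in [Ko] to almost complex structures, the decay argument of Agmon [Ag], Newton iteration on shrinking domains as in [W1], and nilpotent approximation ([T], [RS]).

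In §2 we fix the notation. In §§3, 4, 5 we prove an integrability theorem for almost complex manifolds carrying a suitable weight. In §§6, 7 we construct the almost complex structure and the weight, and in §8 we obtain the embedding. In §9 we give applications, examples among minimal orbits, and the sharpness of the hypothesis.

## §2. Preliminaries on $CR$ manifolds

We use the notation of [AMN]. Let $M$ be a smooth $CR$ manifold of type $(n,k)$, with $k\geq1$, and put $N=n+k$. We denote by $HM$ its holomorphic tangent bundle, by $J$ its partial complex structure, and by $H^0M$ the annihilator of $HM$. The bundle $T^{0,1}M$ is involutive. The Levi form of $\xi\in H^0_pM$ is
$$\mathcal L_\xi(Z)=\tfrac1{2i}\,\xi([Z,\bar Z]),\qquad Z\in T^{1,0}_pM,$$
where $Z$ is extended to a section of $T^{1,0}M$. We write $\lambda_1\geq\lambda_2\geq\cdots$ for the eigenvalues of a Hermitian form.

The manifold $M$ is *locally embeddable* at $p$ if near $p$ there are $N$ smooth $CR$ functions with linearly independent differentials. They define a generic $CR$ embedding of a neighborhood of $p$ into $\mathbb C^N$.

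Let $H_l$ be spanned by the commutators of length at most $l$ of sections of $HM$. We call $p$ a *regular point of finite kind* if all $H_l$ have constant rank near $p$ and $H_r=TM$ near $p$ for some $r$. The least such $r$ is the *kind*. The bracket of vector fields then makes
$$\mathfrak n=\mathfrak n_1\oplus\cdots\oplus\mathfrak n_r,\qquad \mathfrak n_l=(H_l/H_{l-1})_p,$$
into a graded Lie algebra generated by $\mathfrak n_1=H_pM$. This is the nilpotent part of the Levi-Tanaka algebra at $p$ (see [T], [MeN]). The Levi forms at $p$ correspond bijectively to the elements of $\mathfrak n_2^*$.

We say that $M$ is:

- *$2$-pseudoconcave* at $p$ if $\mathcal L_\xi$ has at least two positive eigenvalues for every $\xi\in H^0_pM\setminus\{0\}$;
- *essentially $2$-pseudoconcave* at $p$ if $p$ is a regular point of finite kind and every nonzero Levi form at $p$ has at least two positive eigenvalues.

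The first condition implies the second, because it forces $H_2=TM$ near $p$.

**Lemma 2.1.** *Let $M$ be essentially $2$-pseudoconcave at $p$, and fix scalar products on the $\mathfrak n_l$. There is $c>0$ such that:*

*(i) $\lambda_2(\mathcal L)\geq c\|\mathcal L\|$ for every Levi form $\mathcal L$ at $p$;*

*(ii) for $l\geq2$ and $\xi\in\mathfrak n_{l+1}^*$, the Hermitian form $Z\mapsto\big|\xi([Z,\cdot\,])|_{\mathfrak n_l}\big|^2$ on $T^{1,0}_pM$ satisfies $\lambda_2\geq c|\xi|^2$.*

*Proof.* Statement (i) follows by compactness. For (ii) it suffices, again by compactness, to show that the form has rank at least two when $\xi\neq0$.

Otherwise there is a complex hyperplane $\mathfrak h$ of $\mathfrak n_1$ with $\xi([\mathfrak h,\mathfrak n_l])=0$. A form with two positive eigenvalues cannot vanish on $\mathfrak h$. Hence $[\mathfrak h,\mathfrak h]=\mathfrak n_2$. The subalgebra $\mathfrak s$ generated by $\mathfrak h$ then contains $[\mathfrak n_1,\mathfrak h]$, and so it is an ideal. As it contains $\mathfrak n_2$, it contains every $\mathfrak n_j$ with $j\geq2$. Therefore $\mathfrak n_{l+1}=[\mathfrak h,\mathfrak n_l]$ and $\xi=0$. ∎

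**Lemma 2.2.** *If $M$ is essentially $2$-pseudoconcave at $p$, then every $CR$ function of class $C^1$ near $p$ is smooth near $p$.*

*Proof.* Near $p$ the Levi forms fill a vector bundle of Hermitian forms, isomorphic to $(H_2/H_1)^*$. Its fiber at $p$ contains no nonzero semidefinite form. By separation of convex cones, there is a Hermitian scalar product for which all Levi forms at $p$ have zero trace. The trace conditions are linear in the dual scalar product and have constant rank. Thus the scalar product extends smoothly to a neighborhood of $p$ with the same property.

This means that $M$ is essentially pseudoconcave and of finite kind near $p$. On such manifolds $CR$ functions are smooth ([HN2]). ∎

## §3. Deformations of an almost complex structure

Let $Y$ be a manifold of real dimension $2N$. Let $\theta=(\theta^1,\dots,\theta^N)$ be a column of complex $1$-forms which, together with their conjugates, form a coframe. We denote the dual frame by $Z_a,\bar Z_a$. We write $\nabla u$ for the list of the derivatives, along this frame, of the components of a form $u$.

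Let $\mathcal A^j$ be the space of smooth $\mathbb C^N$-valued forms $\sum_{|I|=j}u_I\bar\theta^I$. A small $\mu\in\mathcal A^1$ defines an almost complex structure $J_\mu$, whose $(1,0)$-forms are spanned by the entries of $\theta_\mu=\theta+\mu$. Its $(0,1)$-vectors are spanned by
$$\bar W_a=\bar Z_a-\textstyle\sum_b\mu^b_aZ_b .$$

Let $\pi_\mu$ be the homomorphism of the exterior algebra that fixes $\bar\theta$ and sends $\theta_\mu$ to $0$. By a *coefficient* we mean a universal polynomial in $\mu$, $\nabla\mu$, their conjugates and the structure functions of the frame. Expanding $d\theta_\mu$ in the coframe $\theta_\mu,\bar\theta$, we get
$$d\theta_\mu=\omega\wedge\theta_\mu+\mathcal N_\mu,\qquad \mathcal N_\mu\in\mathcal A^2,\tag{3.1}$$
where $\omega$ is a matrix of $1$-forms whose components are coefficients. The structure $J_\mu$ is formally integrable exactly when $\mathcal N_\mu=0$.

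Put $d_\omega=d-\omega\wedge$ and
$$D=D_\mu=\pi_\mu d_\omega:\mathcal A^j\to\mathcal A^{j+1}.$$
Then $D$ is the sum of $\sum_a\bar\theta^a\wedge\bar W_a$ and of a matrix of coefficients.

**Lemma 3.1.** *Write $\mathcal N=\mathcal N_\mu$. Then:*

*(i) $D\mathcal N=0$;*

*(ii) $D^2u$ is a sum of products of the types $\mathcal N\cdot u$, $\mathcal N\cdot\nabla u$ and $\nabla\mathcal N\cdot u$, multiplied by coefficients;*

*(iii) for $\alpha\in\mathcal A^1$, the form $\mathcal N_{\mu+\alpha}-\mathcal N-D\alpha$ is a sum of products of a coefficient, one or two components of $\alpha$, and one further component of $\alpha$ or of $\nabla\alpha$.*

*Proof.* Put $\Omega=d\omega-\omega\wedge\omega$. Differentiation of (3.1) gives
$$\Omega\wedge\theta_\mu=-d_\omega\mathcal N .$$
Applying $\pi_\mu$ we get (i). Contracting first with $Z_b$ and then applying $\pi_\mu$, we get $\pi_\mu\Omega^a_b=-\pi_\mu(Z_b\lrcorner\,d_\omega\mathcal N)^a$, which is linear in $\mathcal N$ and $\nabla\mathcal N$.

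Now write $d_\omega u=Du+\sum_b\theta_\mu^b\wedge\beta_b$, with $\beta_b$ linear in $u$ and $\nabla u$. Since $d_\omega^2u=-\Omega\wedge u$, an application of $\pi_\mu d_\omega$ yields
$$D^2u=-\pi_\mu\Omega\wedge u-\textstyle\sum_b\mathcal N^b\wedge\pi_\mu\beta_b .$$
This proves (ii).

Finally $\pi_{\mu+\alpha}\theta_\mu=-\alpha$, and hence $\mathcal N_{\mu+\alpha}=\mathcal N+\pi_{\mu+\alpha}d_\omega\alpha$. On $2$-forms, $\pi_{\mu+\alpha}-\pi_\mu$ is a polynomial of degree two in $\alpha$ without constant term. This proves (iii). ∎

## §4. Weighted estimates

The *complex Hessian* of a real function $\Psi$ on an almost complex manifold is the Hermitian form
$$\operatorname{Hess}\Psi(Z,Z')=Z\bar Z'\Psi-[Z,\bar Z']^{0,1}\Psi$$
on $(1,0)$-vectors. For a smooth $\Psi:Y\to\mathbb R$ we set $Y_a=\{\Psi>a\}$. We call the triple $(Y,\theta,\Psi)$ *admissible* if it satisfies the following conditions.

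- **(A1)** Every $P$ with $\Psi(P)\geq0$ is the center of a chart, defined on a fixed ball of $\mathbb R^{2N}$. In these charts $\theta$, the dual frame and $\Psi-\Psi(P)$ are bounded in every $C^l$ norm, uniformly in $P$.
- **(A2)** There are smooth functions $0\leq\phi_\nu\leq1$, converging pointwise to $1$, such that $\operatorname{supp}\phi_\nu\cap\{\Psi\geq0\}$ is compact and $\nabla\phi_\nu\to0$ uniformly on $\{\Psi\geq0\}$.
- **(A3)** On $\{\Psi\geq0\}$ the third eigenvalue of the matrix $\operatorname{Hess}\Psi(Z_a,Z_b)$, computed for $J_0$, has a positive lower bound.

In this section and the next we fix an admissible triple. Constants depend only on this triple.

Let $dV$ be the volume form of the coframe, and put $\|u\|_l^2=\sum_{j\leq l}\int|\nabla^ju|^2dV$. By (A1), the set $\{\Psi\geq0\}$ has a covering with bounded overlap by balls of any fixed small radius. There are functions $\chi_i$ supported in these balls, with uniformly bounded derivatives, such that $\sum\chi_i^2=1$ on $\{\Psi\geq0\}$. Thus, for $u,v$ supported in $\{\Psi\geq0\}$, the usual Sobolev inequalities hold:
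$$\sup|\nabla^ju|\leq C\|u\|_l\quad(l>N+j),\qquad \|uv\|_l\leq C\|u\|_l\|v\|_{l'}\quad(l\leq l',\ l'>N).\tag{4.1}$$

Put $m=N+3$. We call $\mu\in\mathcal A^1$ *small* if it is supported in $\{\Psi\geq0\}$ and $\|\mu\|_m\leq\varepsilon_0$, where $\varepsilon_0\leq1$ is a sufficiently small constant. Such a $\mu$ is small in $C^2$, and multiplication by a coefficient is bounded for $\|\cdot\|_l$ when $l\leq m-1$.

For $t\geq2$ let $D^*$ be the formal adjoint of $D=D_\mu$ in $L^2(e^{2t\Psi}dV)$, the forms $\bar\theta^I$ being orthonormal. Put $\mathcal D=D+D^*$.

**Lemma 4.1.** *If $\mu$ is small, $1\leq l\leq m$, and $u$ is smooth and supported in $Y_0$, then*
$$\|u\|_l\leq C\big(\|\mathcal Du\|_{l-1}+t\|u\|_{l-1}\big).$$

*Proof.* Let $\mathcal D^0$ be the operator obtained for $\mu=0$ and $t=0$. It is elliptic, uniformly in the charts of (A1). For a compactly supported $v$, (4.1) gives
$$\|(\mathcal D-\mathcal D^0)v\|_{l-1}\leq C\varepsilon_0\|v\|_l+Ct\|v\|_{l-1}.$$
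We apply the elliptic estimate for $\mathcal D^0$ to $v=\chi_iu$, absorb the term containing $\varepsilon_0$, and sum the squares over $i$. ∎

**Proposition 4.2.** *There are $c,t_*>0$ such that, for small $\mu$ and $t\geq t_*$,*
$$c\,t\int|u|^2e^{2t\Psi}dV\leq\int\big(|Du|^2+|D^*u|^2\big)e^{2t\Psi}dV\tag{4.2}$$
*for every $u\in\mathcal A^j$ with $j\leq2$ and compact support in $Y_0$.*

*Proof.* Let $e_a$ denote exterior multiplication by $\bar\theta^a$, and let $\dagger$ denote the adjoint in $L^2(dV)$. Put
$$v=e^{t\Psi}u,\qquad P_a=\bar W_a-t\,\bar W_a\Psi,\qquad P=\textstyle\sum_ae_aP_a .$$
The operators $e^{t\Psi}De^{-t\Psi}$ and $e^{t\Psi}D^*e^{-t\Psi}$ differ from $P$ and $P^\dagger$ by operators of order zero that are bounded independently of $t$. The commutators with the $\chi_i$ are bounded in the same way. It is therefore enough to prove that
$$q(v):=\|Pv\|_0^2+\|P^\dagger v\|_0^2\geq c\,t\|v\|_0^2$$
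for large $t$ and for $v$ supported in a ball of fixed small radius.

We have $P_b^\dagger=-W_b-tW_b\Psi+g_b$, with $g_b$ bounded in $C^1$. Hence
$$[P_a,P_b^\dagger]=[W_b,\bar W_a]-t\,(\bar W_aW_b+W_b\bar W_a)\Psi+O(1).$$
Express the bracket on the right in terms of the $P_c$ and $P_c^\dagger$. This gives
$$[P_a,P_b^\dagger]=-2t\operatorname{Hess}\Psi(W_b,W_a)+\textstyle\sum_c\big(O(1)P_c+O(1)P_c^\dagger\big)+O(1),\tag{4.3}$$
where the Hessian is that of $J_\mu$. As $\mu$ is small in $C^2$, this Hessian is bounded and uniformly Lipschitz, and its third eigenvalue is at least some $c_0>0$.

Fix $0<\epsilon<1/2$. After a constant unitary change of frame, the Hessian is within $\epsilon$ of $\operatorname{diag}(\lambda_1,\dots,\lambda_N)$ on a small ball, with $\lambda_3\geq c_0$. Put $X^2=\sum_a(\|P_av\|_0^2+\|P_a^\dagger v\|_0^2)$. We combine (4.3) with the identity
$$P^\dagger P+PP^\dagger=\textstyle\sum_aP_a^\dagger P_a+\sum_{a,b}e_ae_b^\dagger[P_a,P_b^\dagger].$$
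Up to errors bounded by $C(\epsilon t\|v\|_0^2+X\|v\|_0+\|v\|_0^2)$, we obtain
$$q(v)=\sum_a\|P_av\|_0^2-2t\sum_I\sum_{a\in I}\lambda_a\|v_I\|_0^2,\qquad \|P_av\|_0^2=\|P_a^\dagger v\|_0^2+2t\lambda_a\|v\|_0^2 .$$

Apply the second relation to the fraction $1-\epsilon$ of $\|P_av\|_0^2$ when $\lambda_a>0$, and to the fraction $\epsilon$ otherwise. With errors of the same size,
$$q(v)\geq\epsilon X^2+2t\sum_I\Big(\sum_{\lambda_a>0}\lambda_a-\sum_{a\in I}\lambda_a\Big)\|v_I\|_0^2 .$$
Since $|I|\leq2$, the expression in parentheses is at least $\lambda_3\geq c_0$. The errors are absorbed by taking first $\epsilon$ small and then $t$ large. ∎

## §5. An integrability theorem

For $s,a\geq0$ put
$$\|u\|_{l;s,a}^2=\sum_{j\leq l}\int_{Y_a}|\nabla^ju|^2e^{2s(\Psi-a)}dV .$$
This norm increases with $s$, and
$$\|u\|_{l;s,a'}\leq e^{-s(a'-a)}\|u\|_{l;s,a}\qquad\text{for }a'\geq a.\tag{5.1}$$
Thus a power of $s$ can be gained by giving up a layer of thickness $O(s^{-1}\log s)$.

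It is convenient to have a notation that ignores such powers. Given $t\geq2$ and $a\geq0$, and for $0\leq s\leq2t$, we write
$$[u]_{l,s}\lesssim\varepsilon$$
if $\|u\|_{l;s,a+C/t}\leq t^C\varepsilon$ for a constant $C$ depending only on the triple. We also fix a smooth $\chi:\mathbb R\to[0,1]$, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$.

**Lemma 5.1.** *Let $\mu$ be small, let $u,v$ be smooth on $Y_a$, and let $l,l'\leq m$.*

*(i) If $[u]_{l,s}\lesssim\varepsilon$ and $l>N+j$, then $|\nabla^ju|\,e^{s(\Psi-a)}\leq t^C\varepsilon$ on $Y_{a+C/t}$.*

*(ii) If $[u]_{l,s}\lesssim\varepsilon$ and $[v]_{l',s'}\lesssim\varepsilon'$, with $l\leq l'$, $l'>N$ and $s+s'\leq2t$, then $[uv]_{l,s+s'}\lesssim\varepsilon\varepsilon'$. For $l\leq m-1$, the relation $[u]_{l,s}\lesssim\varepsilon$ is preserved under multiplication by a coefficient.*

*(iii) If $[u]_{0,s}\lesssim\varepsilon$ and $[\mathcal Du]_{l-1,s}\lesssim\varepsilon$, then $[u]_{l,s}\lesssim\varepsilon$.*

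*Proof.* Apply (4.1) and Lemma 4.1 to $\chi(t(\Psi-b))\,e^{s(\Psi-b)}u$ and to the analogous expression for $v$, with $b=a+C/t$. Each derivative of the multiplier costs a factor $O(t)$, and the cutoff equals $1$ on $Y_{b+1/t}$. For (iii), proceed by induction on $l$. ∎

**Proposition 5.2.** *There are constants $\kappa,B,t_*>0$ with the following property. Let $t\geq t_*$ and $a\geq0$, let $\mu$ be small, and suppose that*
$$\varepsilon:=\|\mathcal N_\mu\|_{m-1;t,a}\leq1 .$$
*Put $t'=t+\kappa\sqrt t$ and $a'=a+B\,t^{-1}\log t$. Then there is $\beta\in\mathcal A^1$, supported in $Y_a$, such that*
$$\|\beta\|_m\leq\varepsilon,\qquad\|\beta\|_{m;t,a'}\leq\varepsilon,\qquad\|\mathcal N_{\mu+\beta}\|_{m-1;t',a'}\leq\varepsilon/2 .$$

*Proof.* Write $\mathcal N=\mathcal N_\mu$. Let $\|\cdot\|$ and $\langle\,,\rangle$ refer to the norm $\|\cdot\|_{0;t,a}$, and put $Q(u)=\|Du\|^2+\|D^*u\|^2$.

*Step 1: a Dirichlet problem.* By (4.2), the completion for $Q$ of the space of elements of $\mathcal A^1$ with compact support in $Y_a$ is a space of $L^2$ forms. Let $\alpha$ minimize $\|\mathcal N+D\alpha\|^2+\|D^*\alpha\|^2$ in this space. Put
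$$\eta_2=\mathcal N+D\alpha,\qquad\eta_0=D^*\alpha,\qquad\eta=\eta_2+\eta_0 .$$
The minimization is an orthogonal projection, so $\|\eta\|\leq\varepsilon$ and $Q(\alpha)\leq\varepsilon^2$. By (4.2) also $\|\alpha\|\leq\varepsilon$ for large $t$.

The Euler equation is $D^*\eta_2+D\eta_0=0$. It is elliptic in $\alpha$, and hence $\alpha$ is smooth on $Y_a$. Using Lemma 3.1(i), we obtain on $Y_a$
$$\mathcal D\alpha=\eta-\mathcal N,\qquad\mathcal D\eta=D^2\alpha .\tag{5.2}$$

*Step 2: derivatives.* Suppose that $[\eta]_{l-1,t}\lesssim\varepsilon$ for some $l\leq m$. This holds for $l=1$. The first equation in (5.2) and Lemma 5.1(iii) give $[\alpha]_{l,t}\lesssim\varepsilon$. If $l\leq m-1$, Lemmas 3.1(ii) and 5.1(ii) give $[D^2\alpha]_{l-1,2t}\lesssim\varepsilon^2\leq\varepsilon$. The second equation then gives $[\eta]_{l,t}\lesssim\varepsilon$. By induction,
$$[\alpha]_{m,t}\lesssim\varepsilon,\qquad[\eta]_{m-1,t}\lesssim\varepsilon,\qquad[\mathcal D\eta]_{m-2,2t}\lesssim\varepsilon .\tag{5.3}$$

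*Step 3: improvement of the weight.* Put $s=\kappa\sqrt t$. We may assume $2s\leq t$. Choose $b=a+C/t$ so that the estimates (5.3) hold on $Y_b$, together with
$$(|\mathcal N|+|\nabla\mathcal N|)\,e^{t(\Psi-a)}\leq t^C.\tag{5.4}$$
Let $g_R$ be bounded smooth functions on $[0,\infty)$, with $g_R(0)=0$ and $0\leq g_R'\leq1$, converging pointwise to the identity as $R\to\infty$. Put
$$\zeta=\phi_\nu\,\chi(t(\Psi-b))\,e^{s\,g_R(\Psi-a)} .$$
The form $\zeta\eta$ has compact support in $Y_b$, and
$$\|\mathcal D(\zeta\eta)\|^2=Q(\zeta\eta_2)+Q(\zeta\eta_0)+2\operatorname{Re}\langle D^2(\zeta\eta_0),\zeta\eta_2\rangle .$$

We have $\zeta+|\nabla\zeta|\leq Ct\,e^{s(\Psi-a)}$. By Lemma 3.1(ii), (5.3) and (5.4), the last term is at most $t^C\varepsilon^2$ in absolute value. Therefore (4.2) gives
$$c\,t\|\zeta\eta\|^2\leq\|\mathcal D(\zeta\eta)\|^2+t^C\varepsilon^2 .$$

In $\mathcal D(\zeta\eta)$, the term $\zeta\mathcal D\eta$ has norm at most $t^C\varepsilon$, by (5.3). So does the term containing the derivative of $\chi$, because $s(\Psi-a)$ is bounded on its support. The term containing $\nabla\phi_\nu$ tends to $0$ as $\nu\to\infty$, for fixed $R$. The term containing the derivative of the exponential has norm at most $C_1s\|\zeta\eta\|$, where $C_1$ is independent of $\kappa$.

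We fix $\kappa$ so that $2C_1^2\kappa^2\leq c/2$. Then this last term can be absorbed. Letting $\nu\to\infty$ and then $R\to\infty$, we find $[\eta]_{0,t'}\lesssim\varepsilon$. By (5.3) and Lemma 5.1(iii),
$$[\eta]_{m-1,t'}\lesssim\varepsilon .$$

*Step 4: conclusion.* Lemmas 3.1(iii) and 5.1(ii) give $[\mathcal N_{\mu+\alpha}-\eta_2]_{m-1,2t}\lesssim\varepsilon$. Hence
$$[\mathcal N_{\mu+\alpha}]_{m-1,t'}\lesssim\varepsilon,\qquad[\alpha]_{m,t}\lesssim\varepsilon .$$
Put $\beta=\chi(t(\Psi-a')+1)\,\alpha$, which equals $\alpha$ on $Y_{a'}$. By (5.1), each of the three norms in the statement is at most $t^{C-B}\varepsilon$, with $C$ independent of $B$. We take $B$ large. ∎

**Theorem 5.3.** *Let $(Y,\theta,\Psi)$ be admissible. Let $t\geq t_*$, and assume that $\|\mathcal N_0\|_{m-1;t,0}<\infty$. Then there are $b\geq0$ and a form $\mu$ of class $C^2$ such that, on $Y_b$,*
$$\mathcal N_\mu=0,\qquad|\mu|+|\nabla\mu|+|\nabla^2\mu|=O(e^{-t\Psi}).$$

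*Proof.* By (5.1) we can choose $a_0$ with $\|\mathcal N_0\|_{m-1;t,a_0}\leq\varepsilon_0/2$. Starting from $\mu_0=0$ and $t_0=t$, apply Proposition 5.2 repeatedly. We obtain $\mu_{j+1}=\mu_j+\beta_j$, with
$$t_{j+1}=t_j+\kappa\sqrt{t_j},\qquad a_{j+1}=a_j+B\,t_j^{-1}\log t_j,\qquad\|\mathcal N_{\mu_j}\|_{m-1;t_j,a_j}\leq2^{-j-1}\varepsilon_0 .$$
Since $\|\beta_j\|_m\leq2^{-j-1}\varepsilon_0$, every $\mu_j$ is small and the process continues indefinitely.

We have $\sqrt{t_{j+1}}-\sqrt{t_j}\geq\kappa/3$. Thus $t_j$ grows at least quadratically, and the $a_j$ have a finite limit $a_\infty$.

The $\mu_j$ converge in $C^2$ to a form $\mu$, and $\mathcal N_\mu=0$ on $Y_{a_\infty}$. Moreover
$$\|\mu\|_{m;t,a_\infty}\leq\textstyle\sum_j\|\beta_j\|_{m;t_j,a_{j+1}}\leq\varepsilon_0 .$$
The pointwise bound follows from (4.1), with $b=a_\infty+1$. ∎

## §6. The formal complexification and its nilpotent model

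Let $p$ be a regular point of finite kind of $M$. On a neighborhood $U$ of $p$, choose a real frame $E_1,\dots,E_{2n+k}$ and weights $w_i$ such that $H_l$ is spanned by the $E_i$ with $w_i\leq l$. We assume that the first $2n$ fields are $X_j,JX_j$, and we put $\bar L_j=X_j+iJX_j$. We call the remaining fields $T_1,\dots,T_k$, and their weights $l_1,\dots,l_k$.

On $U\times\mathbb R^k$, with coordinates $y$ in the second factor, consider the vector field $\Theta=\sum_hy_hT_h$. The operator $\exp(i\operatorname{ad}\Theta)$ is well defined on vector fields whose coefficients are formal power series in $y$. By Borel's lemma there are smooth complex vector fields $\bar V_1,\dots,\bar V_N$ whose Taylor series along $y=0$ are
$$\bar V_j\sim\exp(i\operatorname{ad}\Theta)\bar L_j,\qquad\bar V_{n+h}\sim\exp(i\operatorname{ad}\Theta)\,\partial_{y_h}.\tag{6.1}$$
We give the weight $l_h$ to $y_h$ and to $\partial_{y_h}$. We give $\bar V_a$ the weight $v_a$, where $v_j=1$ and $v_{n+h}=l_h$.

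**Lemma 6.1.** *(i) Near $(p,0)$ the $\bar V_a$ span the $(0,1)$-bundle of an almost complex structure. The submanifold $U\times\{0\}$ is generic, and its induced $CR$ structure is the given one.*

*(ii) The components of $[\bar V_a,\bar V_b]$ along the $V_c$ vanish to infinite order at $y=0$.*

*(iii) Let $f$ be the coefficient in $\bar V_a$ of an element of weight $w$ of the frame $E_i,\partial_{y_h}$. The Taylor series of $f$ in $y$ contains only monomials of weight at least $w-v_a$. At $p$, its part of weight exactly $w-v_a$ is obtained by computing (6.1) with the bracket of $\mathfrak n$.*

*Proof.* At $y=0$ we have $\bar V_j=\bar L_j$ and $\bar V_{n+h}=\partial_{y_h}-iT_h$. This gives (i).

The operator $\exp(i\operatorname{ad}\Theta)$ preserves brackets, and it is semilinear with respect to the automorphism $\exp(i\Theta)$ of the ring of formal power series. The module spanned by the $\bar L_j$ and the $\partial_{y_h}$ is involutive, and hence so is its image. This gives (ii).

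A commutator of frame fields of total weight $w$ is a section of $H_w$, and its class modulo $H_{w-1}$ at $p$ is computed in $\mathfrak n$. This gives (iii). ∎

Now let $\mathbf N$ be the simply connected Lie group with Lie algebra $\mathfrak n$. We repeat the construction with the left invariant fields defined by the classes of the $E_i(p)$, and we identify $\mathbb R^k$ with $\mathfrak n_2\oplus\cdots\oplus\mathfrak n_r$.

In this case the series (6.1) are finite. Modulo the $T_h$ of weight larger than $v_a$, the field $\bar V_a$ equals its value at $y=0$. So the $V_a,\bar V_a$ form a frame on all of $\mathbf N\times\mathbb R^k$. We call this almost complex manifold the *model*. Its structure is invariant under left translations and under the dilations $\delta_\lambda$, which multiply $\mathfrak n_l$ by $\lambda^l$ in both factors.

## §7. A gauge for the model

A *gauge* is a smooth positive function $\rho$ on $\mathbb R^k\setminus\{0\}$ with $\rho(\delta_\lambda y)=\lambda\rho(y)$.

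**Proposition 7.1.** *Let $M$ be essentially $2$-pseudoconcave at $p$. There is a gauge $\rho$ such that, on the model, the complex Hessian of $-\log\rho(y)$ has at least three positive eigenvalues wherever $y\neq0$.*

*Proof.* In this proof $y_l,u_l,w_l,\xi_l$ denote components in $\mathfrak n_l$ or in its complexification. The $T_h$ are taken to be orthonormal.

*Step 1: a family of gauges.* Define $\rho_1(u)$ by $\sum_l|u_l|^2\rho_1^{-2l}=1$. Put $F=-\log\rho_1$ and $\Lambda u=(l\,u_l)_l$. Then $dF(\Lambda u)=-1$. Differentiating the defining equation and this identity, we find for $|u|=1$
$$\xi:=\operatorname{grad}F(u)=-\frac u{\langle u,\Lambda u\rangle},\qquad F''(\Lambda u,\Lambda u)=\frac{|\Lambda u|^2}{\langle u,\Lambda u\rangle}\geq2 .\tag{7.1}$$

For small $\gamma,\epsilon>0$ let $k_2=1$ and $k_l/k_{l+1}=\gamma^l$, and set
$$\rho(y)=\rho_1(u),\qquad y_l=\epsilon\,k_lu_l .$$
We shall choose $\gamma$ first and then $\epsilon$. By invariance it is enough to consider the points $(e,y)$ with $|u|=1$.

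*Step 2: the Hessian.* For $Z=\sum z_jL_j$ and $w\in\mathbb C^k$ put $V(Z)=\sum z_jV_j$ and $V'(w)=\sum w^hV_{n+h}$. Then $V(Z)y=0$ and $V'(w)y=w$.

It follows that the Hessian of the $h$-th coordinate of $y$, evaluated on $(V_a,V_b)$, is minus the coefficient of $\bar V_{n+h}$ in $[V_a,\bar V_b]$. This is a polynomial in $y$, homogeneous of weight $l_h-v_a-v_b$. At $y=0$, (6.1) gives
$$[V_j,\bar V_{j'}]=[L_j,\bar L_{j'}],\qquad[V_j,\bar V_{n+h}]=-2i[L_j,T_h],\qquad T_h=\tfrac1{2i}(V_{n+h}-\bar V_{n+h}).$$
Thus at $y=0$ the vector valued Hessian of $y$ satisfies
$$\operatorname{Hess}y\,(V(Z),V(Z))=\tfrac1{2i}[Z,\bar Z],\qquad\operatorname{Hess}y\,(V(Z),V'(w))=-[Z,\bar w].$$

By the chain rule, the value of $\operatorname{Hess}(-\log\rho)$ on the vector $V(Z)+V'\big((\epsilon k_lw_l)_l\big)$ is
$$\epsilon^{-1}\mathcal L_{\xi_2}(Z)+G_u(Z,w)+O(\epsilon)(|Z|^2+|w|^2).\tag{7.2}$$
The last term is uniform in $u$ for fixed $\gamma$, and
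$$G_u(Z,w)=e_u(Z)+2\operatorname{Re}\langle A_uZ,w\rangle+F''(w,\bar w).$$
Here $A_u$ is defined by
$$\langle A_uZ,w\rangle=-\sum_{l=2}^{r-1}\gamma^l\,\xi_{l+1}([Z,\bar w_l]).$$
The form $e_u$ comes from the part of $\operatorname{Hess}y\,(V(Z),V(Z))$ that is linear in $y$. By homogeneity, its component in $\mathfrak n_{l+2}$ involves only $y_l$. Therefore
$$|e_u(Z)|\leq C\sum_{l=2}^{r-2}\gamma^l|u_l|\cdot\gamma^{l+1}|u_{l+2}|\cdot|Z|^2,$$
with $C$ independent of $\gamma$. The form $G_u$ is continuous in $u$ and does not depend on $\epsilon$.

*Step 3: the points with $u_2=0$.* These exist only when $r\geq3$. Put
$$S^2=\sum_{l=2}^{r-1}\gamma^{2l}|u_{l+1}|^2 .$$
Since $u_2=0$, we have $\gamma^l|u_l|\leq\gamma S$ for all $l$. Hence
$$|e_u(Z)|\leq C\gamma S^2|Z|^2,\qquad|\langle A_uZ,\Lambda u\rangle|\leq C\gamma S|Z| .$$

Take $w=c_1A_uZ+\tau\Lambda u$, with $\tau\in\mathbb C$. By (7.1), $F''(w,\bar w)\geq\frac32|\tau|^2-Cc_1^2|A_uZ|^2$. For a small $c_1>0$, independent of $\gamma$, we obtain
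$$G_u(Z,w)\geq c_1|A_uZ|^2+|\tau|^2-C\gamma S^2|Z|^2 .\tag{7.3}$$

By Lemma 2.1(ii), the nonnegative form $c_1|A_uZ|^2$ has second eigenvalue at least $c_2S^2$. By Lemma 2.1(i), every Levi form $\mathcal L$ then satisfies
$$\lambda_2\big(\mathcal L+c_1|A_u\cdot|^2\big)\geq\max\big(c\|\mathcal L\|,\;c_2S^2-\|\mathcal L\|\big)\geq c_3S^2 .$$
The positive constants $c_2,c_3$ do not depend on $\gamma$ or on $\mathcal L$.

Fix $\gamma$ so that $C\gamma\leq c_3/2$ in (7.3). Now $S$ has a positive lower bound. So the form $\mathcal L(Z)+G_u(Z,w)$ has third eigenvalue at least some $c_4>0$, for all Levi forms $\mathcal L$ and all unit vectors $u$ with $u_2=0$. By the continuity of $G_u$, the bound $c_4/2$ holds when $|u_2|\leq c_5$, for some $c_5>0$. At these points (7.2) has three positive eigenvalues for all small $\epsilon$.

*Step 4: the points with $|u_2|\geq c_5$.* If $r=2$, these are all the points, with $c_5=1$. By Lemma 2.1(i), there is a two-dimensional space on which $\mathcal L_{\xi_2}(Z)\geq c_6|Z|^2$. Take $Z$ in this space and $w=\tau\Lambda u$. By (7.1), for small $\epsilon$ the form (7.2) is at least
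$$(c_6\epsilon^{-1}-C)|Z|^2+|\tau|^2 .$$
So it is positive definite on a three-dimensional space. ∎

## §8. The embedding theorem

**Theorem 8.1.** *A smooth $CR$ manifold that is essentially $2$-pseudoconcave at $p$ is locally embeddable at $p$.*

*Proof.* We keep the notation of §6, and let $\rho$ be the gauge of Proposition 7.1. Take coordinates $x$ on $U$ centered at $p$. For small $R$ and large $A$, put $\sigma(x)=R^2-|x|^2$ and
$$Y=\{\sigma(x)>0,\ 0<\rho(y)<R\},\qquad\Psi=\log\frac{\sigma(x)}{\rho(y)}-A,\qquad Z_a=\rho^{v_a}V_a .$$
Let $\theta,\bar\theta$ be the coframe dual to $Z_a,\bar Z_a$.

*Step 1: the triple $(Y,\theta,\Psi)$ is admissible.* Write a point of $Y$ as $P=(x_0,\delta_\lambda y')$, with $\rho(y')=1$. On a small fixed ball of $\mathbb R^{2n+k}\times\mathbb R^k$ consider the map
$$\Phi_P(z,z')=\Big(\exp\big(\textstyle\sum_i\lambda^{w_i}z_iE_i\big)x_0,\ \ \delta_\lambda(y'+z')\Big).$$
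It is a chart, because its first component is the restriction of a rescaled exponential chart.

If $[E_i,E_j]=\sum_hc_{ij}^hE_h$, then $c^h_{ij}=0$ for $w_h>w_i+w_j$. So the structure functions $\tilde c^h_{ij}=\lambda^{w_i+w_j-w_h}c_{ij}^h$ of the frame $\lambda^{w_i}E_i$, read in the chart, are smooth in $(z,x_0,\lambda)$ up to $\lambda=0$. For $(x_0,\lambda)=(p,0)$ they are the structure constants of $\mathfrak n$.

In exponential coordinates, the dual coframe at $z$ is the value at $\tau=1$ of the solution of Cartan's linear equation
$$\frac{d\varphi^h}{d\tau}=dz_h-\sum_{i,j}\tilde c^h_{ij}(\tau z)\,z_i\,\varphi^j,\qquad\varphi(0)=0 .$$
Hence the fields $\lambda^{w_i}E_i$, read in the chart, are smooth in the parameters near $(x_0,\lambda)=(p,0)$, and at this value they are the left invariant fields of $\mathbf N$. By Lemma 6.1(iii) and Taylor's formula, the fields $\lambda^{v_a}V_a$ are likewise smooth in the parameters, and at $(p,0)$ they are those of the model.

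We also have $\rho\circ\Phi_P=\lambda\,\rho(y'+z')$. If $\Psi(P)\geq0$, then $\lambda\leq e^{-A}\sigma(x_0)$. Therefore $\log\sigma\circ\Phi_P-\log\sigma(x_0)$ is $O(e^{-A})$ in every $C^l$ norm, and for large $A$ the image of the chart lies in $Y$.

The parameter $y'$ ranges over a compact set. For $R$ small and $A$ large we thus obtain (A1), and (A3) follows from Proposition 7.1 by continuity. For (A2) we take $\phi_\nu=\chi(2+\nu^{-1}\log\rho)$.

*Step 2: correction of the structure.* By Lemma 6.1(ii), the form $\mathcal N_0$ and all its derivatives are $O(\rho^j)$ for every $j$. Both $e^{t\Psi}$ and the density of $dV$ grow at most like a power of $1/\rho$. Hence $\|\mathcal N_0\|_{m-1;t,0}<\infty$ for every $t$.

Apply Theorem 5.3 with $t\geq\max(t_*,5r)$. The set $Y_b$ contains all points near $(p,0)$ with $y\neq0$, and at these points $e^{-\Psi}$ is comparable to $\rho$. The $(0,1)$-bundle of $J_\mu$ is spanned by the fields
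$$\bar V_a-\textstyle\sum_c\rho^{\,v_c-v_a}\mu_a^c\,V_c .$$
An ordinary derivative costs at most a factor $\rho^{-r}$ compared with $\nabla$, and $\rho^r=O(|y|)$. So the functions $\rho^{v_c-v_a}\mu^c_a$ and their ordinary derivatives of order at most two are $O(\rho^{t-3r})=O(|y|^2)$.

Extend these functions by zero on $y=0$. We obtain an almost complex structure of class $C^2$ on a full neighborhood of $(p,0)$. It is formally integrable by continuity, and along $y=0$ it coincides with the structure of Lemma 6.1.

*Step 3: the embedding.* A formally integrable almost complex structure of class $C^2$ has local holomorphic coordinates of class $C^2$ ([NW], see also [W1]). Their restrictions to the generic submanifold $U\times\{0\}$ are $N$ $CR$ functions with linearly independent differentials. They are smooth near $p$ by Lemma 2.2. ∎

**Corollary 8.2.** *Every smooth $2$-pseudoconcave $CR$ manifold is locally embeddable at each of its points.* ∎

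**Corollary 8.3.** *If $M$ is essentially $2$-pseudoconcave at every point, then $M$ has a generic $CR$ embedding into a complex manifold, and all germs of $CR$ functions extend holomorphically to this manifold.*

*Proof.* Nacinovich and Porten [NP] proved both conclusions for locally embeddable $CR$ manifolds on which all $CR$ distributions are smooth. Local embeddability is Theorem 8.1. The proof of Lemma 2.2 shows that $M$ is locally essentially pseudoconcave and of finite kind, so its $CR$ distributions are smooth by [HN2]. ∎

## §9. $CR$ bundles and minimal orbits

A *$CR$ vector bundle* on $M$ is a smooth complex vector bundle $E$ with a partial connection $\bar\partial_E$ along $T^{0,1}M$ such that $\bar\partial_E^2=0$.

**Theorem 9.1.** *Let $M$ be essentially $2$-pseudoconcave at $p$, and let $E$ be a $CR$ vector bundle on $M$. Let $f$ be a smooth $E$-valued $(0,1)$-form near $p$ with $\bar\partial_Ef=0$, and let $e\in E_p$. Then there is a smooth section $u$ near $p$ with*
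$$\bar\partial_Eu=f,\qquad u(p)=e .$$
*In particular $E$ has a frame of $CR$ sections near $p$, and the Poincaré lemma holds at $p$ in degree one.*

*Proof.* In a smooth trivialization of rank $d$, the equation reads $\bar L_ju+A_ju=f_j$. On $U\times\mathbb C^d$, with fiber coordinates $\zeta$, consider the fields
$$\bar L_j+(f_j-A_j\zeta)\cdot\partial_\zeta,\qquad\partial_{\bar\zeta_1},\dots,\partial_{\bar\zeta_d}.$$
The conditions $\bar\partial_E^2=0$ and $\bar\partial_Ef=0$ say that they span an involutive bundle. Thus they define a $CR$ structure. Its bundles $H_l$ are the inverse images of those of $M$, and its Levi forms are the pullbacks of those of $M$. So it is essentially $2$-pseudoconcave at $(p,e)$.

By Theorem 8.1 there is a smooth $CR$ map $F$ into $\mathbb C^d$, defined near $(p,e)$, with $\partial F/\partial\zeta$ invertible. Define $u$ by $F(x,u(x))=F(p,e)$ and $u(p)=e$. Applying $\bar L_j$ to this identity gives $\bar L_ju=f_j-A_ju$. ∎

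A minimal orbit in a complex flag manifold is homogeneous. If it is fundamental in the sense of [AMN], all its points are therefore regular and of finite kind. Essential $2$-pseudoconcavity at a regular point depends only on the pair $(\mathfrak n,J)$. So, when an orbit has this property, Theorems 8.1 and 9.1 apply to every regular $CR$ structure with the same Levi-Tanaka algebra.

**Example 9.2.** Consider $\mathbf G=\mathbf{SL}(d,\mathbb C)$ as a real form of $\mathbf{SL}(d,\mathbb C)\times\mathbf{SL}(d,\mathbb C)$. Fix
$$0=d_0<d_1<\cdots<d_r<d_{r+1}=d,\qquad r\geq2,$$
and put $b_j=d_{j+1}-d_j$. In the Satake diagram, cross the node $d_j$ of the first component for odd $j$, and the node $d_j$ of the second component for even $j$.

The minimal orbit $M$ is the manifold of flags $\ell_{d_1}\subset\cdots\subset\ell_{d_r}$ in $\mathbb C^d$. It is embedded in the product of the manifold of its subflags of odd index with the conjugate of the manifold of its subflags of even index.

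Here $\mathfrak n$ consists of the strictly lower triangular block matrices with block sizes $b_0,\dots,b_r$, and so $M$ has kind $r$. An element of $\mathfrak n_1$ is a sequence of linear maps $A_j:\mathbb C^{b_{j-1}}\to\mathbb C^{b_j}$, on which $J$ acts alternately by $i$ and by $-i$. The Levi forms are
$$\operatorname{Re}\sum_{j=1}^{r-1}\operatorname{tr}(\Xi_jA_{j+1}A_j),$$
with arbitrary matrices $\Xi_j$. The restriction of this form to the variables $A_j,A_{j+1}$ has $b_j\cdot\operatorname{rank}\Xi_j$ positive eigenvalues.

Hence $M$ is essentially $2$-pseudoconcave if and only if $b_1,\dots,b_{r-1}\geq2$. For $r\geq3$, some nonzero characteristic covectors have zero Levi form, so that $M$ is not even $1$-pseudoconcave in the sense of [HN1].

**Remark 9.3.** Two eigenvalues cannot be replaced by one, in any codimension. By [JT] there are smooth $CR$ manifolds of hypersurface type, with Levi signature $(1,n-1)$ and $n\geq2$, that are not locally embeddable. Take the product of one of them with $k-1$ hyperquadrics of signature $(2,2)$. It has codimension $k$, and the Levi form of each nonzero characteristic covector has a positive eigenvalue. It is not locally embeddable, since an embedding would restrict to one of the first factor.
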